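\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\dbar}{\bar\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Sup-norm estimates on symmetric domains]{The exact range of degrees for the sup-norm estimate for $\dbar$ on bounded symmetric domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We settle, in every degree, the problem of Henkin, Leiterer and Sergeev on sup-norm estimates for the Cauchy--Riemann equation on the classical domains. More generally, on any bounded symmetric domain the estimate holds for $(0,q)$-forms if and only if $q$ exceeds the sum, over the irreducible factors, of the dimensions of their largest boundary faces.
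\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\C^n$ be a bounded domain and let $1\le q\le n$. We say that \emph{the sup-norm estimate holds in degree $q$} if every $\dbar$-closed form $f\in L^\infty_{(0,q)}(\Omega)$ can be written as $f=\dbar u$ with
\begin{equation}\label{est}
\|u\|_{L^\infty(\Omega)}\le C_\Omega\|f\|_{L^\infty(\Omega)}.
\end{equation}
Forms are measured in the Euclidean norm, and $\dbar$ is taken in the sense of distributions.

On smooth strictly pseudoconvex domains, \eqref{est} was obtained in 1970 by Grauert and Lieb \cite{GL} and by Henkin \cite{He1}; see also Kerzman \cite{Ke} and, for all degrees, \O vrelid \cite{Ov}. Pseudoconvexity alone is not enough, by examples of Sibony \cite{Si} and Berndtsson \cite{Be}. Du \cite{Du} has recently given a counterexample with real-analytic boundary. For products, the study began with Henkin \cite{He2} on the bidisc, and Sergeev and Henkin \cite{SH} treated products of strictly convex domains. After work of Fassina and Pan \cite{FP} and of Dong, Pan and Zhang \cite{DPZ}, the estimate for the canonical solution with bounded data on products of planar domains was proved by Yuan \cite{Yu} and by Li \cite{Li}.

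Balls and polydiscs are the simplest bounded symmetric domains. The boundary of an irreducible symmetric domain of higher rank is singular, and it contains a continuous family of complex faces that meet along their edges. Henkin and Leiterer \cite{HL} and Sergeev raised the following problem (see \cite[Section 5]{DLT}): \emph{does the sup-norm estimate hold on the classical domains?} Sergeev \cite{Se1,Se2} constructed integral solutions on the future tube, an unbounded model of the Lie ball, and studied their boundary behavior. Dong, Li and Treuer \cite{DLT} proved pointwise estimates for the canonical solution, and obtained bounded solutions under a hypothesis on $f$ stronger than boundedness.

We answer the question for all bounded symmetric domains and all degrees. Throughout, $\Omega$ is in its circular convex (Harish-Chandra) realization. If $\Omega$ is irreducible, let $d(\Omega)$ be the complex dimension of its largest boundary faces:
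\begin{center}
\begin{tabular}{l|c}
$\Omega$ & $d(\Omega)$\\ \hline
unit ball of $r\times s$ matrices & $(r-1)(s-1)$\\
unit ball of symmetric $r\times r$ matrices & $r(r-1)/2$\\
unit ball of skew-symmetric $s\times s$ matrices & $(s-2)(s-3)/2$\\
Lie ball in $\C^n$, $n\ge3$ & $1$\\
exceptional domains in $\C^{16}$ and $\C^{27}$ & $5$ and $10$
\end{tabular}
\end{center}
If $\Omega=\Omega_1\times\dots\times\Omega_k$ with irreducible factors, put $d(\Omega)=\sum_i d(\Omega_i)$. Our main result is the following.

\begin{theorem}\label{main}
Let $\Omega\subset\C^n$ be a bounded symmetric domain and let $1\le q\le n$.

{\rm(i)} If $q>d(\Omega)$, the sup-norm estimate holds in degree $q$.

{\rm(ii)} If $q\le d(\Omega)$, there is a $\dbar$-closed $(0,q)$-form $f$, continuous on $\overline\Omega$, for which $\dbar u=f$ has no bounded solution.
\end{theorem}

Thus the estimate holds on a Lie ball exactly for $q\ge2$, and on the ball of $r\times s$ matrices exactly for $q>(r-1)(s-1)$. The case $d(\Omega)=0$ is the known case of products of balls.

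For (i), we construct on each irreducible factor a homotopy formula which gains $N^{-1/2}$ at frequency $N$, and whose remainder vanishes in degrees above $d(\Omega_i)$. To combine the factors we use the closedness of $f$ to choose, scale by scale, the variable in which to integrate. This is a dyadic form of the device in \cite{FP}, \cite{DPZ} and \cite[Section 4]{Li}. For (ii), we superpose plane waves that are separated over the interior of a face and overlap over its boundary. The use of such overlaps goes back to Fefferman \cite{Fe}.

Section 2 describes the Siegel realization and its fibration over a face. Section 3 contains the homotopy formula. In Section 4 we show that the sup-norm estimate produces solutions on a face which are small near part of its boundary. Theorem \ref{main} is proved in Section 5, and Section 6 contains some remarks.

\section{Siegel domains and their faces}

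We write $\la Z\ra=1+|Z|$. A form always means a form of type $(0,q)$, and closed means $\dbar$-closed.

\subsection{The Cayley transform}

We use the following standard description of an irreducible $\Omega$; see \cite{KW}, \cite[\S10]{Lo} and \cite[Chapter V]{Sa}. There is a simple Euclidean Jordan algebra $U$, with unit $e$, trace form $\la\cdot,\cdot\ra$ and open cone $\mathcal C$. There are also a Hermitian space $W$, possibly zero, and a linear map $\varrho$ from $U$ to the Hermitian operators on $W$, with $\varrho(e)=I$ and $\varrho(a^2)=\varrho(a)^2$. Define $F:W\to\overline{\mathcal C}$ by $\la a,F(t)\ra=(\varrho(a)t,t)$, and let
\[
D=\{Z=(z,t)\in U_\C\times W:\ Y:=\im z-F(t)\in\mathcal C\}.
\]
In suitable linear coordinates,
\[
\gamma(z,t)=\big(e-2i(z+ie)^{-1},\ 2\varrho((z+ie)^{-1})t\big)
\]
maps $D$ biholomorphically onto $\Omega$.

Put $p(z,t)=\det(e-z)$. Then $p(0)=1$, and $Q=1/(p\circ\gamma)$ is a constant multiple of the polynomial $\det(z+ie)$. Both $Q\gamma$ and $p\,\gamma^{-1}$ are polynomial maps. Since $\Omega$ is bounded, it follows that
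\begin{equation}\label{Q}
\la Z\ra\le C|Q(Z)|,\qquad Z\in\overline D.
\end{equation}
For reducible $\Omega$ we take the products of the objects $D,\gamma,p,Q$ of the factors. These properties persist.

\begin{lemma}\label{cayley}
The following are equivalent.

{\rm(a)} The sup-norm estimate holds on $\Omega$ in degree $q$.

{\rm(b)} For every $M\ge0$ there are $C,M'$ such that every closed $(0,q)$-form on $D$ with $|f|\le\la Z\ra^M$ equals $\dbar u$ with $|u|\le C\la Z\ra^{M'}$.

{\rm(c)} There are $C,M$ such that every closed $(0,q)$-form that is smooth near $\overline D$ and satisfies $|f|\le\la Z\ra^{-M}$ on $D$ equals $\dbar u$ on $D$ with $|u|\le C\la Z\ra^{M}$.
\end{lemma}

\begin{proof}
Assume (a), and let $f$ be as in (b). For large $L$, the form $(\gamma^{-1})^*(Q^{-L}f)$ is bounded. If $v$ is a bounded solution for it, take $u=Q^L\gamma^*v$. This proves (b), and (b) clearly implies (c).

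Assume (c). Let $f$ be closed and smooth near $\overline\Omega$, with $|f|\le1$ on $\Omega$. Apply (c) to $\gamma^*(p^Lf)$ for large $L$, transfer the solution to $\Omega$, and multiply it by $p^L$. This gives a solution for $p^{2L}f$ with a uniform bound. As $\Omega$ is circular, the same holds with $p$ replaced by $p_j=p(\lambda_j\,\cdot)$, where $\lambda_0,\dots,\lambda_{\deg p}$ are distinct unimodular numbers.

The $p_j$ have no common zero, because $\lambda\mapsto p(\lambda Z)$ is a nonzero polynomial of degree at most $\deg p$. Hence $1=\sum_j g_jp_j^{2L}$ for some polynomials $g_j$. Combining the solutions with the coefficients $g_j$ gives \eqref{est} for $f$. A general bounded closed form is handled by dilation, mollification and weak-$*$ compactness.
\end{proof}

We call (b) \emph{property $(T_q)$}. It is invariant under polynomial automorphisms of $\C^n$.

\subsection{The fibration over a face}

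Let $D$ be irreducible, and fix a primitive idempotent $c$. We have the Peirce decompositions
\[
U=\R c\oplus U_{1/2}\oplus U_0,\qquad W=W_1\oplus W_0,\quad W_1=\varrho(c)W.
\]
The data $(U_0,W_0)$ define an irreducible symmetric Siegel domain $D'$ of rank one less; it is a point if $D$ has rank one. It is the Siegel model of a largest face of $\Omega$, so $\dim D'=d(\Omega)$. Let $w=(z_0,t_0)$ be the component of $Z$ in $(U_0)_\C\times W_0$. The $U_0$-component $Y_0$ of $Y$ depends only on $w$.

For $\theta\in U_{1/2}$, let $\theta^\#$ be the $U_0$-component of $\theta^2$. Its trace is $|\theta|^2/2$. By the formula for Frobenius transformations \cite[\S VI.3]{FK}, the rank-one elements of $\overline{\mathcal C}$ whose $c$-coefficient is $1$ are exactly the elements
\[
c_\theta=c+\theta+\theta^\#.
\]
Those whose $c$-coefficient is $0$ lie in $U_0$. For $\theta\ne0$, the element $\theta^\#=\lim_{s\to\infty}s^{-2}c_{s\theta}$ is one of the latter.

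The operator $\varrho(\theta)$ interchanges $W_1$ and $W_0$. Therefore
\[
\la c_\theta,F(t)\ra=|t(\theta)|^2,\qquad t(\theta):=t_1+\varrho(\theta)t_0\in W_1.
\]
Identify $W_1$ with $\C^b$ by an orthonormal basis, and denote the complex bilinear product by a dot. For $h=(\theta,\beta)\in U_{1/2}\times\R^b=\R^m$, put
\[
\ell_Z(h)=\la c_\theta,z\ra-i\,t(\theta)\cdot t(\theta)-4\beta\cdot t(\theta)+2i|\beta|^2 .
\]
This is a quadratic polynomial in $h$, which we write as
\[
\ell_Z(h)=\zeta_0+\zeta\cdot h+\tfrac12\tau(w)h\cdot h .
\]
Here $\zeta_0=\la c,z\ra-it_1\cdot t_1$, the $\beta$-component of $\zeta$ is $-4t_1$, and its $\theta$-component is $z_{1/2}$ plus a bilinear expression in $(t_1,t_0)$. So $Z\mapsto(\zeta_0,\zeta,w)$ is a polynomial automorphism. Real translations of $\zeta_0$ and of the $\theta$-component of $\zeta$ correspond to real translations of $z$ by $\R c\oplus U_{1/2}$.

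Write $(\zeta_0,\zeta)=(x_0,x)+i(y_0,y)$ and $A(w)=\im\tau(w)$. Completing the square gives
\begin{align}
\im\ell_Z(h)&=\la c_\theta,Y\ra+2|\beta-\im t(\theta)|^2,\label{iml}\\
\tfrac12A(w)h\cdot h&=\la\theta^\#,Y_0\ra+2|\beta-\im(\varrho(\theta)t_0)|^2.\label{A}
\end{align}
In particular $A>0$ on $D'$. An element of $U$ lies in $\mathcal C$ exactly when it pairs positively with all rank-one elements of $\overline{\mathcal C}$. Hence $Z\in D$ if and only if $w\in D'$ and $\im\ell_Z>0$ on $\R^m$. That is,
\begin{equation}\label{model}
D=\{(\zeta_0,\zeta,w):\ w\in D',\ \ \sigma:=y_0-\tfrac12A(w)^{-1}y\cdot y>0\}.
\end{equation}
This is a version of the classical realization as a Siegel domain of the third kind \cite{WK,Sa}.

When $D$ has rank at least two, the construction can be repeated on $D'$. We mark the resulting objects with primes, so that $w=(\zeta_0',\zeta',w')$ with $w'\in D''$.

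\begin{lemma}\label{twostep}
Let $D$ have rank at least two. Then $\det A=0$ on $\partial D'$. Moreover, the coordinates on $D'$ can be chosen so that, for some injective linear map $\iota:\R\times\R^{m'}\to\R^m$,
\begin{equation}\label{block}
\iota^TA(w)\,\iota=\begin{pmatrix}2y_0'&y'^{\,T}\\ y'&A'(w')\end{pmatrix}.
\end{equation}
\end{lemma}

\begin{proof}
Let $c'\in U_0$ be a primitive idempotent. Since $U$ is simple, there is $\theta_0\in U_{1/2}(c)\cap U_{1/2}(c')$ with $\theta_0^2=c+c'$, and thus $\theta_0^\#=c'$. At each point of $\partial D'$ one can choose $c'$ with $\la c',Y_0\ra=0$. Then \eqref{A} shows that $A$ is degenerate there.

Now fix $c'$ and $\theta_0$. Let $\theta=\theta_0+\eta$ with $\eta\in U_{1/2}(c)\cap U_0(c')$. By the Peirce rules,
\[
\theta^\#=c'+\theta'+\eta^\#,\qquad \theta':=2\theta_0\eta\in U_{1/2}(c')\cap U_0(c).
\]
As $\theta^\#$ has rank one, it equals $c'_{\theta'}$. Comparing traces gives $|\theta'|=|\eta|$. By the symmetry between $c$ and $c'$, the map $\eta\mapsto\theta'$ is therefore bijective.

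Write $t_0=t_1'+t_0'$ according to $W_0=W_1'\oplus W_0'$. The operator $\varrho(\theta_0)$ maps $W_1'$ isometrically onto $W_1$ and vanishes on $W_0'$, while $\varrho(\eta)$ vanishes on $W_1'$. Hence $\varrho(\theta')t_0'=\varrho(\theta_0)\varrho(\eta)t_0'$, and
\[
\varrho(\theta)t_0=\varrho(\theta_0)\big(t_1'+\varrho(\theta')t_0'\big).
\]
Choose the basis of $W_1'$ that corresponds to the basis of $W_1$ under $\varrho(\theta_0)$. Then \eqref{A} at $(\theta,\beta)$ coincides with \eqref{iml} for $D'$ at $(\theta',\beta)$. This is \eqref{block}, with $\iota(s,\theta',\beta)=(s\theta_0+\eta,\beta)$.
\end{proof}

\section{A homotopy formula on an irreducible domain}

In this section $D$ is irreducible and $d=\dim D'$.

We begin with a general observation. Consider a domain with coordinates $(z,w)$, $z=x+iy$, which is invariant under translations in $x$. Write a form as
\[
f=\int e^{i\xi\cdot z}f_\xi\,d\xi,
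\]
where the coefficients of $f_\xi$ do not depend on $x$. Then $(\dbar f)_\xi=\dbar f_\xi$. If we identify $d\bar z$ with $-2i\,dy$, the operator $\dbar$ on such forms becomes the exterior derivative in $(y,w)$, modulo the ideal generated by $dw$.

Let $\psi_s(y,w)=(y^s,w)$, $0\le s\le1$, be a homotopy starting at the identity. It may depend on $\xi$. It preserves that ideal, so the usual homotopy formula gives
\begin{equation}\label{cartan}
f_\xi=\psi_1^*f_\xi+\dbar kf_\xi+k\dbar f_\xi,\qquad
k=-\int_0^1\partial_s\lrcorner\,\psi^*\,ds.
\end{equation}
In terms of the ordinary Fourier transform $\hat f=e^{-\xi\cdot y}f_\xi$, the coefficients of the pull-back and of the integrand of $k$ are sums of terms
\begin{equation}\label{terms}
e^{\xi\cdot(y^s-y)}\,J\,\hat f_I(\xi;y^s,w).
\end{equation}
Here $J$ is a minor of the Jacobian matrix of $\psi$. In the case of $k$, this minor contains the column of $s$-derivatives.

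By the \emph{norm} of a Fourier multiplier we mean the $L^1$ norm of its kernel. It is invariant under linear changes of the frequency variables.

Fix a primitive idempotent $c$ and a compact set $S\subset\{\xi\in U:\la\xi,c\ra>0\}$. Let $\mathcal G_N$ be the space of smooth forms on $\overline D$ that vanish for large $|\im z|+|t|$, decrease rapidly in $\re z$ together with all derivatives, and have spectrum in $NS$ with respect to $\re z$.

\begin{lemma}\label{sector}
For $N\ge1$ there are linear operators $R$ and $K$, of degrees $0$ and $-1$, from $\mathcal G_N$ to the smooth forms on $D+ie/N$, such that
\[
g=Rg+\dbar Kg+K\dbar g,\qquad Rg=0\ \text{ if }\deg g>d,
\]
and, with $C$ independent of $N$,
\[
|Rg(Z)|+N^{1/2}|Kg(Z)|\le C\la Z\ra^C\sup_D\la t\ra^n|g|.
\]
\end{lemma}

\begin{proof}
We use the coordinates \eqref{model}, in which the coefficients of $g$ are bounded by $C\sup\la t\ra^n|g|$. The symbol $\lesssim$ will allow a factor $C\la Z\ra^C$.

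Take the Fourier transform in $(x_0,x)$, and write the frequency as $(\lambda,\lambda\alpha)$. On the spectrum of $g$, the ratio $\lambda/N$ stays in a compact subset of $(0,\infty)$ and the $\theta$-component of $\alpha$ is bounded.

Put $B=A^{1/2}$, and let $\partial$ denote any real first derivative in $w$. On $D+ie/N$ we have $\la\theta^\#,Y_0\ra\ge|\theta|^2/(2N)$. By \eqref{A} and the identity $B\,\partial B+\partial B\,B=\partial A$,
\begin{equation}\label{Bbounds}
|B|+|\partial A|\lesssim1,\qquad |B^{-1}|+|\partial B|\lesssim N^{1/2}.
\end{equation}
Also $|B^{-1}y|^2<2y_0\lesssim1$.

\smallskip
\emph{Step 1: the homotopy.} For $\eta\in\R^m$ with $|\eta|\le1$ and for $0<s\le1$, set
\[
h=\alpha+(sN)^{-1/2}B^{-1}\eta,\qquad X=(sN)^{1/2}(B^{-1}y+Bh),\qquad P=sN\sigma,
\]
and define $\psi_s$ by
\begin{equation}\label{psi}
y^s=(1-s)y-sAh,\qquad y_0^s=(1-s)\sigma+\tfrac12|B^{-1}y^s|^2.
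\end{equation}
These points stay in $\overline D$. Expanding, we find
\begin{equation}\label{expand}
\begin{split}
y^s&=(1-s)y-sA\alpha-(s/N)^{1/2}B\eta=y-(s/N)^{1/2}BX,\\
y_0^s&=(1-s)y_0+\tfrac s2A\alpha\cdot\alpha+(s/N)^{1/2}B\alpha\cdot\eta+\frac{|\eta|^2-(1-s)|X|^2}{2N},\\
X&=(sN)^{1/2}(B^{-1}y+B\alpha)+\eta .
\end{split}
\end{equation}
Thus $\psi_s$ is smooth in $\sqrt s$ and $\psi_0$ is the identity. The map $\psi_1$ depends only on $w$, so $\psi_1^*$ annihilates forms of degree greater than $d$. From \eqref{psi} and \eqref{expand},
\begin{equation}\label{phase}
\lambda\big[(y_0-y_0^s)+\alpha\cdot(y-y^s)\big]=\frac\lambda N\Big(P+\big(1-\tfrac s2\big)|X|^2-\eta\cdot X\Big).
\end{equation}

Average \eqref{cartan} in $\eta$ against a smooth probability density $\kappa$ supported in the unit ball, and invert the Fourier transform. This defines $R$ and $K$. The integrals and their derivatives converge absolutely, because \eqref{phase} is bounded below and $\hat g$ decreases rapidly. It remains to prove the estimate.

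\smallskip
\emph{Step 2: the multipliers.} Fix $(y_0,y,w)$ and $s$, and replace the variable of integration $\eta$ by $h$. Then $d\eta=dX$. For fixed $h$, the point \eqref{psi} and the quantities $X$ and $P$ do not depend on the frequency. Introduce
\[
\mu=\lambda/N,\qquad \nu=\mu\eta=(s/N)^{1/2}B(\lambda h-\lambda\alpha).
\]
These are linear coordinates on the frequency space. By \eqref{phase}, the term \eqref{terms} applies the multiplier
\begin{equation}\label{mult}
\phi(\mu)\,\kappa(\nu/\mu)\,\exp\Big(-\mu P-\mu\big(1-\tfrac s2\big)|X|^2+\nu\cdot X\Big)\,J
\end{equation}
to the restriction of a coefficient of $g$ to a single real plane. Here $\phi\in C_c^\infty(0,\infty)$ is a fixed function equal to $1$ on the spectrum.

We may discard those $h$ for which the support of \eqref{mult} misses the spectrum of $g$. For the others, \eqref{Bbounds} shows that the $\theta$-component of $\sqrt s\,h$ is $\lesssim1$. Moreover
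\[
\sqrt s\,|Bh|\le N^{-1/2}|X|+|B^{-1}y|,
\]
so \eqref{A} controls the $\beta$-component. Hence $\sqrt s\,|h|\lesssim1+|X|$. It follows that
\[
\sqrt s\,\alpha=\sqrt s\,h-N^{-1/2}B^{-1}\eta
\]
is a polynomial in $\eta$ whose coefficients are $\lesssim1+|X|$.

\smallskip
\emph{Step 3: the Jacobian.} The derivatives of $\psi$ are taken with $\alpha$ and $\eta$ fixed, and are then expressed in terms of $h$ and $\eta$. From \eqref{expand},
\[
\partial_yX=(sN)^{1/2}B^{-1},\qquad
\partial X=-B^{-1}\partial B\,(X-\eta)+(sN)^{1/2}B^{-1}\partial A\,\alpha .
\]
Together with \eqref{Bbounds} and \eqref{expand}, this shows that all first derivatives of $(y_0^s,y^s)$ in $(y_0,y,w)$ are polynomials in $\eta$ with coefficients $\lesssim(1+|X|)^2$. Next,
\[
\partial_sy^s=-(sN)^{-1/2}B\big(X-\tfrac\eta2\big),\qquad
\partial_sy_0^s=-\sigma-(sN)^{-1/2}B^{-1}y^s\cdot\big(X-\tfrac\eta2\big).
\]
We have $\sigma\le(y_0P/(sN))^{1/2}$ and $|B^{-1}y^s|\lesssim1+|X|$. So these two expressions have coefficients $\lesssim(sN)^{-1/2}(1+P+|X|^2)$.

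The function \eqref{mult} is supported in a fixed compact set of $(\mu,\nu)$ on which $\mu$ is bounded below. Estimating finitely many derivatives, we see that for some $\epsilon>0$ its multiplier norm is
\[
\lesssim e^{-\epsilon|X|^2}\ \text{ in the case of }R,\qquad
\lesssim(sN)^{-1/2}e^{-\epsilon|X|^2}\ \text{ in the case of }K.
\]
Integrate with respect to $dX$ and, for $K$, with respect to $ds$. Returning to the coordinates $(z,t)$ costs one more factor $C\la Z\ra^C$.
\end{proof}

A \emph{test form} is the restriction to $\overline D$ of a smooth compactly supported form on $\C^n$. Given $M$, and an operator $T$ defined on test forms, let $\|T\|$ be the least constant such that $|f|\le\la Z\ra^{-M}$ implies $|Tf|\le\|T\|\la Z\ra^M$ on $D$.

Fix $\phi_0\in C_c^\infty(U)$ equal to $1$ near $0$. For $j\in\mathbb Z$, let $\Delta_j$ be the multiplier $\phi_0(2^{-j}\xi)-\phi_0(2^{1-j}\xi)$ in the variable $\re z$.

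\begin{proposition}\label{dyadic}
If $M$ is large, there are linear operators $R_j$ and $K_j$ on test forms, of degrees $0$ and $-1$, such that $R_j=0$ in degrees greater than $d$ and
\[
\Delta_j=R_j+\dbar K_j+K_j\dbar,\qquad \|R_j\|\le C,\qquad\|K_j\|\le C2^{-|j|/2}\qquad(j\in\mathbb Z).
\]
\end{proposition}

\begin{proof}
Put $N=2^j$ and let $|f|\le\la Z\ra^{-M}$. The primitive idempotents span $U$. So the symbol of $\Delta_j$ is a fixed finite sum of functions $\chi(\xi/N)$, where $\chi\in C_c^\infty(U)$ and, for some primitive idempotent $c$, the function $\la\xi,c\ra$ is either negative or positive on the whole support of $\chi$. We treat each $\chi$ separately.

\smallskip
\emph{Negative case.} Use \eqref{cartan} with $\im z\mapsto\im z+sc$, $0\le s<\infty$. There is no remainder, since $f$ has compact support. The multipliers are $\chi(\xi/N)e^{s\la\xi,c\ra}$. Their norms are at most $Ce^{-\epsilon Ns}$, so the homotopy operator is bounded by $C/N$. If $N\le1$, their kernels are pointwise at most $CN$, and $f$ is uniformly integrable in $(\re z,s)$. So the operator is then bounded by $CN$.

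\smallskip
\emph{Positive case.} First use \eqref{cartan} with $\im z\mapsto\im z+se$, $0\le s\le2/N$. In the same way, the homotopy operator is bounded by $C\min(N,1/N)$. The remainder is $g(Z+ie/N)$, where $g$ is obtained by applying the multiplier $\chi(\xi/N)e^{2\la\xi,e\ra/N}$ to $f(Z+ie/N)$. The map $f\mapsto g$ commutes with $\dbar$, and $g\in\mathcal G_N$ with $S=\operatorname{supp}\chi$. Since $\im z\in\overline{\mathcal C}$ on $\overline D$,
\begin{equation}\label{g}
|g|\le C\min(1,N)^{M/2}\la t\ra^{-M/2}.
\end{equation}
For $N\ge1$, apply Lemma \ref{sector} to $g$ and evaluate at $Z+ie/N$.

For $N<1$, conjugate the case $N=1$ of that lemma by the automorphism $(z,t)\mapsto(z/N,t/\sqrt N)$ of $D$. This loses a factor $N^{-C}$, with $C$ independent of $M$. For large $M$, \eqref{g} absorbs the loss and leaves a factor $N$.
\end{proof}

\section{Solutions on a face}

Now let $D=D_1\times\dots\times D_k$. Apply \eqref{model} to the first $l$ factors. Then $D$ is fibered over
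\[
\mathcal B=D_1'\times\dots\times D_l'\times D_{l+1}\times\dots\times D_k.
\]
Let $w$ denote any polynomial coordinates on $\mathcal B$, and let $(\zeta_0,\zeta)\in\C^l\times\C^m$ collect the fiber variables. Let $A(w)$ be the direct sum of the matrices of the first $l$ factors, and put $|h|_w^2=A(w)h\cdot h$.

For $h=(h^1,\dots,h^l)\in\R^m$, the function $E_h=\exp\big(i\sum_j\ell_{Z_j}(h^j)\big)$ is holomorphic, and
\begin{equation}\label{E}
|E_h|=\exp\Big(-\sum_j\sigma_j-\tfrac12|h-h^*|_w^2\Big),\qquad h^*=-A(w)^{-1}y.
\end{equation}

\begin{lemma}\label{face}
Suppose that $D$ has property $(T_q)$. Let $\omega$ be a closed $(0,q)$-form on $\mathcal B$ with $|\omega|\le\la w\ra^M$. Let $\Theta\subset\R^m$ be a finite set which is $1$-separated for $|\cdot|_w$ whenever $w\in\operatorname{supp}\omega$. Then there are forms $v_h$ on $\mathcal B$, $h\in\Theta$, such that $\dbar v_h=\omega$ and
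\begin{equation}\label{bessel}
\sum_{h\in\Theta}|v_h(w)|^2e^{-|h-h^*|_w^2}\le C\la w\ra^{2M'}
\end{equation}
for almost every $w$ and all $h^*\in\R^m$. The constants $C,M'$ depend on $M$, but not otherwise on $\omega$ or $\Theta$. In particular, $\mathcal B$ has property $(T_q)$.
\end{lemma}

\begin{proof}
By \eqref{E} and the separation, $\sum_{h\in\Theta}|E_h|\le C_m$ over the support of $\omega$. So $f=\sum_hE_h\,\omega$ is closed, and $|f|\le C_m\la w\ra^M$.

The maps $\delta_\epsilon(\zeta_0,\zeta,w)=(\epsilon^2\zeta_0,\epsilon\zeta,w)$, $0<\epsilon\le1$, are automorphisms of $D$, and $(\delta_\epsilon^{-1})^*f$ has the same bound as $f$. Solve for this form by $(T_q)$ and pull the solution back. We obtain $u_\epsilon$ with
\[
\dbar u_\epsilon=f,\qquad |u_\epsilon|\le C\la\delta_\epsilon(\zeta_0,\zeta,w)\ra^{M'}.
\]
The coefficients of $u_\epsilon$ that involve a fiber differential carry an additional factor $\epsilon$. A local weak-$*$ limit as $\epsilon\to0$ is therefore a solution $u$ that involves only $d\bar w$ and satisfies $|u|\le C\la w\ra^{M'}$. Since $f$ also involves only $d\bar w$, the coefficients of $u$ are holomorphic in the fiber variables.

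Under real translations of $(\zeta_0,\zeta)$, the functions $E_h$ transform by distinct characters $\chi_h$. Average the translates of $u$ against $\overline{\chi_h}$ over large cubes. Let $u_h$, $h\in\Theta$, be weak-$*$ limits along a common sequence of cubes. Then $\dbar u_h=E_h\omega$, and $u_h$ transforms by $\chi_h$. Thus $v_h=u_h/E_h$ is translation invariant and holomorphic along the fibers, which are convex. So $v_h$ is a form on $\mathcal B$, and $\dbar v_h=\omega$.

The characters are asymptotically orthonormal on large cubes. Bessel's inequality therefore gives $\sum_h|u_h|^2\le C\la w\ra^{2M'}$. Now use \eqref{E} and let all $\sigma_j\to0$ to obtain \eqref{bessel}. For the last assertion, take $\Theta=\{0\}$ and $h^*=0$.
\end{proof}

Next we choose $\Theta$ so that many of its points come together where $A(w)$ degenerates.

\begin{lemma}\label{small}
Suppose that $D$ has property $(T_q)$. Let $\Lambda_1,\dots,\Lambda_r$ be nonzero subspaces of $\R^m$, and put
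\[
\rho(w)=\prod_j\det\big(A(w)|_{\Lambda_j}\big).
\]
There are constants $C,M_0$ with the following property. Let $\omega\ne0$ be a closed $(0,q)$-form on $\mathcal B$ with $|\omega|\le1$. Assume that, for some $C_1$,
\[
C_1^{-1}|h|\le|h|_w\le C_1|h|\qquad\Big(h\in\bigcup_j\Lambda_j,\ w\in\operatorname{supp}\omega\Big).
\]
Then for every $\epsilon>0$ there are $\delta>0$ and a solution of $\dbar v=\omega$ such that
\[
|v|\le C\la w\ra^{M_0}\ \text{ on }\mathcal B,\qquad |v|\le C\epsilon\la w\ra^{M_0}\ \text{ on }\mathcal B\cap\{\rho<\delta\}.
\]
\end{lemma}

\begin{proof}
We choose finite sets $\Theta_j\subset\Lambda_j$ and radii $R_j\ge1$ successively. Take a lattice in $\Lambda_j$ whose nonzero vectors have length at least $C_1(1+2C_1\sum_{i<j}R_i)$. Let $\Theta_j$ consist of its points with $|h|\le R_j$, where $R_j$ is so large that
\[
R_j^{\dim\Lambda_j-1}\le\epsilon^2\,\#\Theta_j.
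\]
Put $\Theta=\Theta_1+\dots+\Theta_r$. By looking at the last index at which two sums differ, we see that $\#\Theta=\prod_j\#\Theta_j$ and that $\Theta$ is $1$-separated over $\operatorname{supp}\omega$.

Let $v$ be the average of the forms $v_h$ from Lemma \ref{face}. If $\Theta$ is covered by $\mathcal N(w)$ unit balls of the norm $|\cdot|_w$, then \eqref{bessel} gives
\[
|v(w)|^2\le\frac1{\#\Theta}\sum_h|v_h(w)|^2\le C\la w\ra^{2M'}\,\frac{\mathcal N(w)}{\#\Theta}.
\]
One can always take $\mathcal N(w)\le\#\Theta$, and this gives the first bound.

If $\delta$ is small and $\rho(w)<\delta$, some $A(w)|_{\Lambda_j}$ has an eigenvalue at most $R_j^{-2}$. In the norm $|\cdot|_w$, the set $\Theta_j$ then lies in an ellipsoid in $\Lambda_j$ with one semiaxis at most $1$ and the others at most $R_j|A(w)|^{1/2}$. It is covered by $C\la w\ra^CR_j^{\dim\Lambda_j-1}$ unit balls. Since $\Theta$ is a union of $\#\Theta/\#\Theta_j$ translates of $\Theta_j$, we can take $\mathcal N(w)\le C\la w\ra^C\epsilon^2\,\#\Theta$. This gives the second bound.
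\end{proof}

\section{Proof of Theorem \ref{main}}

Let $D=D_1\times\dots\times D_k$ be the Siegel realization of $\Omega$, and put $d_i=\dim D_i'$.

\subsection{The case $q>d(\Omega)$}

Apply Proposition \ref{dyadic} to each factor, with a common $M$, and put
\[
L^i_j=\Delta^i_j-R^i_j=\dbar K^i_j+K^i_j\dbar,\qquad S^i_J=\sum_{|j|\le J}\Delta^i_j .
\]
These operators commute with $\dbar$ and have uniformly bounded norms.

We let tensor products of operators act, with the usual sign rule, on finite sums of exterior products of test forms on the factors. Their norms are defined as in Section 3, with the weight $\prod_i\la Z_i\ra$. By applying the factors one at a time, we see that the norm of a tensor product is at most a constant times the product of the norms.

Let $f$ be such a finite sum, of degree $q>\sum_i d_i$. Every monomial of $f$ has degree greater than $d_i$ in some factor $D_i$. Hence
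\[
\bigotimes_i\Big(S^i_J-\sum_{|j|\le J}L^i_j\Big)f=\bigotimes_i\Big(\sum_{|j|\le J}R^i_j\Big)f=0.
\]
Put $S_J=\bigotimes_iS^i_J$. After expansion, $S_Jf$ is a sum of terms $\pm Tf$ with $T=T_1\otimes\dots\otimes T_k$. Each $T_i$ is either $S^i_J$ or some $L^i_{j_i}$, and the second possibility occurs at least once.

In each term choose a factor $L^i_{j_i}$ with $|j_i|$ maximal, and replace it by $K^i_{j_i}$. The resulting operator $T'$ satisfies
\[
T=\dbar T'+T'\dbar,\qquad \|T'\|\le C2^{-\max|j_i|/2}.
\]
There are at most $C(l+1)^{k-1}$ terms with $\max|j_i|=l$. Summing, we obtain operators $H_J$ with
\begin{equation}\label{hom}
S_Jf=\dbar H_Jf+H_J\dbar f,\qquad \|H_J\|\le C\sum_{l\ge0}(l+1)^{k-1}2^{-l/2}<\infty .
\end{equation}

Now let $f$ be closed and smooth near $\overline D$, with $|f|\le\prod_i\la Z_i\ra^{-M}$. Cut it off at a large radius and approximate the result in $C^1$ by finite sums of products. This gives forms $f_\nu\to f$, locally uniformly, with
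\[
|f_\nu|\le2\prod_i\la Z_i\ra^{-M},\qquad |\dbar f_\nu|\le\nu^{-1}\prod_i\la Z_i\ra^{-M}\qquad\text{on }D.
\]
Choose $J_\nu$ so that $|S_{J_\nu}f_\nu-f_\nu|\le1/\nu$. By \eqref{hom}, a local weak-$*$ limit $u$ of the forms $H_{J_\nu}f_\nu$ satisfies $\dbar u=f$ and $|u|\le C\prod_i\la Z_i\ra^M$. This is condition (c) of Lemma \ref{cayley}, with exponent $kM$. Part (i) follows.

\subsection{The case $q\le d(\Omega)$}

Suppose that every closed $(0,q)$-form continuous on $\overline\Omega$ has a bounded solution. By the open mapping theorem, \eqref{est} holds for these forms. By dilation, mollification and weak-$*$ compactness it holds for all bounded closed forms. So $D$ has property $(T_q)$. We shall derive a contradiction.

Write $q=\sum_i q_i$ with $0\le q_i\le d_i$. By Lemma \ref{face}, property $(T_q)$ survives when a factor $D_i$ is replaced by $D_i'$. Repeating this, we remove the factors with $q_i=0$ and arrange that
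\[
\dim D_i''<q_i\le\dim D_i'
\]
for all the others. We shall apply Lemma \ref{small} on $\mathcal B=\prod_iD_i'$. In Steps 1 and 2 we work on one factor and drop the index $i$.

\smallskip
\emph{Step 1: a real submanifold of $D'$.} We have $q=1+a+\dim D''$ for some $0\le a\le m'$. Split $\zeta'=(\zeta'_*,\zeta'_\perp)\in\C^a\times\C^{m'-a}$, and put
\[
\pi(w)=(\zeta_0',\zeta_*',w')\in\C^q.
\]
With $\iota$ as in Lemma \ref{twostep}, let $\Lambda_1=\iota(0\times\R^{m'})$ and $\Lambda_2=\iota(\R\times\R^a)$. We omit $\Lambda_1$ if $m'=0$, in which case $D''$ is a point. By \eqref{block}, the restrictions of $A$ to these subspaces have the matrices
\[
A'(w')\qquad\text{and}\qquad A_2=\begin{pmatrix}2y_0'&y_*'^{\,T}\\ y_*'&A'_{**}(w')\end{pmatrix}.
\]
Both depend only on $\pi(w)$. Let $G\subset\C^q$ be the open set where $w'\in D''$ and $A_2>0$. Define
\[
\Sigma=\{w:\ \pi(w)\in G,\ \ y'_\perp=A'_{\perp*}(A'_{**})^{-1}y'_*\}.
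\]
On $\Sigma$ we have
\[
(A')^{-1}y'\cdot y'=(A'_{**})^{-1}y'_*\cdot y'_*<2y_0'.
\]
Hence $\Sigma\subset D'$, and $|y'|\le C\la\pi(w)\ra^C$ on $\Sigma$. The set $\Sigma$ is a semialgebraic manifold, parametrized by $(\pi(w),x'_\perp)\in G\times\R^{m'-a}$. Its real dimension is $q+\dim D'$. By Lemma \ref{twostep}, $\det A'$ vanishes on $\partial D''$. Therefore
\begin{equation}\label{frontier}
\det A'\,\det A_2=0\qquad\text{on }\overline\Sigma\setminus\Sigma .
\end{equation}

\smallskip
\emph{Step 2: a holomorphic weight.} We claim that for every $L$ there is a holomorphic function $\Phi$ on $D'$ such that, on $\Sigma$,
\begin{equation}\label{weight}
|\Phi|\le C\la w\ra^{-L},\qquad \int\Phi\,dx'_\perp=\varphi(\pi(w)),
\end{equation}
where $\varphi$ is holomorphic and has no zeros on $G$.

Take $\kappa\in C_c^\infty(\R^{m'-a})$ with $\kappa(0)=1$, and put
\[
\Phi_0(w)=\int e^{i\ell'_w(0,h_\perp)}\kappa(h_\perp)\,dh_\perp .
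\]
The exponential has modulus at most one. So integration by parts gives
\[
|\Phi_0|\le C_L\la\pi(w)\ra^{C_L}\la x'_\perp\ra^{-L}\qquad\text{on }\Sigma.
\]
By Fourier inversion, $\int\Phi_0\,dx'_\perp=(2\pi)^{m'-a}e^{i\zeta_0'}$.

Let $Q_*$ be the product of the polynomial $Q$ of $D''$ and the functions $\ell'_w(h)+i$, where $h$ runs over $0$ and a basis of $\R^a$. This is a polynomial in $\pi(w)$, and each factor is bounded away from zero on $G$. By \eqref{Q} and the definition of $\ell'$, we have $\la\pi(w)\ra\le C|Q_*|^2$ on $G$. Thus $\Phi=Q_*^{-L'}\Phi_0$ satisfies \eqref{weight} for large $L'$.

\smallskip
\emph{Step 3: Stokes' theorem.} From now on $\pi,G,\Sigma,\Phi,\varphi$ denote the products of these objects over all factors. Apply Lemma \ref{small} to the subspaces $\Lambda_1,\Lambda_2$ of all factors. Its exponent $M_0$ does not depend on $\omega$. Fix $L>M_0+\dim\Sigma$, and choose $\Phi$ as in Step 2.

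Let $\chi\in C_c^\infty(G)$ be nonnegative and not identically zero. Let $\omega$ be the pull-back under $\pi$ of the $(0,q)$-form on $\C^q$ with coefficient $\chi\overline\varphi$, scaled so that $|\omega|\le1$. Then $\omega$ is closed and satisfies the hypothesis of Lemma \ref{small}. If $dw$ denotes the holomorphic volume form of $\mathcal B$, then \eqref{weight} gives
\begin{equation}\label{nonzero}
\int_\Sigma\Phi\,\omega\wedge dw=\text{const}\cdot\int_G\chi|\varphi|^2\ne0 .
\end{equation}

Given $\epsilon>0$, take $v$ and $\delta$ from Lemma \ref{small}. Let $s\in(0,\delta)$ be a regular value of $\rho|_\Sigma$ which is smaller than the minimum of $\rho$ on $\operatorname{supp}\omega$. By \eqref{frontier} and Sard's theorem, for almost every $R$ the set
\[
\Sigma_R=\Sigma\cap\{\rho\ge s,\ |w|\le R\}
\]
is a compact manifold with corners in $\mathcal B$.

We have $d(\Phi\,v\wedge dw)=\Phi\,\omega\wedge dw$. Apply Stokes' theorem on $\Sigma_R$ to mollifications of $v$, and pass to the limit. The two bounds for $v$ give
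\begin{equation}\label{stokes}
\Big|\int_{\Sigma_R}\Phi\,\omega\wedge dw\Big|\le
C\epsilon\int_{\Sigma\cap\{\rho=s\}}\la w\ra^{M_0-L}
+CR^{M_0-L}\operatorname{vol}\big(\Sigma\cap\{|w|=R\}\big).
\end{equation}

A semialgebraic set of dimension $\nu$ contained in a ball of radius $R$ has $\nu$-dimensional volume at most $CR^\nu$. Here $C$ depends only on the ambient dimension and on the number and degrees of the defining polynomials \cite[Chapter 5]{YC}. We use this with $\nu=\dim\Sigma-1$. Summation over dyadic shells shows that the first integral on the right of \eqref{stokes} is bounded independently of $s$. The last term tends to zero as $R\to\infty$.

So the integral \eqref{nonzero} has modulus at most $C\epsilon$ for every $\epsilon>0$. This contradiction proves (ii), and completes the proof of Theorem \ref{main}. \qed

\section{Remarks}

For irreducible $\Omega$, the condition $q>d(\Omega)$ says that $\partial\Omega$ contains no complex variety of dimension $q$. By the theorem of Fu and Straube \cite{FS} on convex domains, this is equivalent to compactness of the $\dbar$-Neumann operator on $(0,q)$-forms. So on an irreducible symmetric domain, the sup-norm estimate and compactness hold in exactly the same degrees. On a reducible domain they do not, as the polydisc shows.

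For every $q\ge1$, the unit ball of $2\times(q+1)$ matrices is a bounded convex domain in $\C^{2q+2}$ on which the estimate fails in degrees $1,\dots,q$ and holds in all higher degrees.

The solution constructed in Section 5.1 is in general not the canonical one. We make no claim about the boundedness of the canonical solution when $q>d(\Omega)>0$.

\end{document}
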